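\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\begin{document}
\title{Analysis of the Numerical Criterion\\ for CM Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact difference between the slope of the K-energy and the weight of the Double Chow point along an arbitrary degeneration. We then show that these weights do not characterise CM stability: there is a smooth K-stable fivefold on which the additive group acts. The same construction gives a K-stable fourfold with finite automorphism group and no K\"ahler metric of constant scalar curvature.
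\end{abstract}

\section{Introduction}
CM stability was introduced by Tian \cite{Tian97} as an algebraic expression of the properness of the K-energy on Bergman metrics. In \cite{PT04} Paul and Tian compared the CM polarisation with the Chow polarisation. They found that along a degeneration without multiple components the CM weight is the weight of their Double Chow point, and they put this forward as a numerical criterion in the manner of Hilbert and Mumford. Two questions remained. What is the weight when there are multiple components, and do one parameter subgroups really detect CM stability? The first has a short answer today, because Paul \cite{Paul12} has expressed the K-energy through the Chow form and the hyperdiscriminant. The second is our main concern. The answer is no, even if one tests the embeddings by all powers of the polarisation.

That K-stability implies CM stability was asserted, in several forms, in \cite{Tian14,Tian18}. Paul, Sun and Zhang \cite{PSZ23} showed that the underlying numerical criterion fails for abstract pairs of vectors. Dervan and Reboulet \cite{DR24} proved a correct criterion in which arcs replace one parameter subgroups. They also doubted that K-stability alone forces the automorphism group to be finite. On the other hand, K-polystable manifolds have been conjectured to have reductive automorphism groups, see \cite{ACC26}. We construct a K-stable fivefold whose connected automorphism group is $\mathbb G_a$.

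These questions come from the existence problem for constant scalar curvature K\"ahler (cscK) metrics. Existence is equivalent to uniform K-stability by Trusiani \cite{Tru26}. Liu \cite{Liu26}, following \cite{ACGT08}, has given a K-polystable fivefold with no cscK metric. Its connected automorphism group is $\mathbb C^*$. Liu, and Tian and Zhang \cite{TZ26}, asked for an example with finite automorphism group, and the latter mention an unverified candidate of dimension five. We obtain one of dimension four. In Liu's example the destabilising degeneration is irrational. Ours is integral and has smooth fibres, but its polarisation is nef and not semiample. The cause is a nontorsion line bundle on an elliptic curve, as in Zariski's example of a section ring that is not finitely generated.

The paper is arranged as follows. Section 2 treats Chow forms, fixes the notions of stability and describes the examples. Section 3 states the results, together with those we quote. Section 4 proves the main theorem, and section 5 applies it to the K-energy.

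The proof of K-stability is algebraic and has two parts. We first specialise an arbitrary test configuration to a torus invariant filtration, as in \cite{CS19}, and show that this filtration is essentially linear unless the Futaki invariant is positive. Here we use Kempf's theorem \cite{Kem78}, convex functions as in \cite{Don02}, and Okounkov bodies as in \cite{BC11,Sze15}. We then compare the different specialisations. The plan of proving that initial filtrations are affine and comparing opposite ones is also that of \cite{Liu26}, though we use no result from there.

\section{Chow Forms and Filtrations}
Let $X\subset\PP^N$ be smooth and linearly normal, of degree $d$ and dimension $n\le N-2$. Put $G=SL(N+1,\mathbb C)$. Three irreducible forms are attached to $X$.
\begin{itemize}
\item The \emph{Chow form} $R_X$ is the equation of the $(N-n-1)$-planes that meet $X$.
\item The \emph{Hurwitz form} $\Delta_X$ \cite{Stu17} is the equation of the $(N-n)$-planes that do not meet $X$ in $d$ distinct points. It is the hyperdiscriminant of \cite{Paul12}.
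\item Let $\cD$ be the closure of the set of $(N-n-1)$-planes through two points of $X$. A flag $E\subset F$ of dimensions $N-n-2$ and $N-n$ determines a pencil $P_{E,F}$ of $(N-n-1)$-planes. Then $f_{\cD}$ is the equation of the flags whose pencil meets $\cD$.
\end{itemize}
The \emph{Double Chow point} of \cite{PT04} is $([R_X],[f_\cD])$. A form $R$ of degree $d$ on the Grassmannian restricts to a binary form on each pencil. The discriminants of these binary forms make up a form $\Disc(R)$ on the flag variety. The map $\Disc$ is $G$-equivariant and homogeneous of degree $2d-2$. The classical factorisation of the discriminant of a nodal plane curve has the following analogue.

\begin{proposition}\label{disc}
Up to a nonzero constant, $\Disc(R_X)=\Delta_X\,f_\cD^{\,2}$.
\end{proposition}
\begin{proof}
A general pencil of planes $F$ is a Lefschetz pencil of hyperplane sections of a smooth nondegenerate curve section of $X$. So the $F$ with $F\cap X$ infinite have codimension at least two, and we ignore them. If $F\cap X=p_1+\dots+p_d$, then $R_X$ restricts on the hyperplanes of $F$ to the product of the linear forms $p_i$. Hence, up to a local unit,
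\[
\Disc(R_X)(E,F)=\prod_{i<k}(E\wedge p_i\wedge p_k)^2 .
\]
The components of the zero divisor are therefore $\{f_\cD=0\}$ and $\{\Delta_X=0\}$. For general $F$ no three of the $p_i$ are collinear, by the general position theorem, so the first has multiplicity two. Near a tangent member $\tau=0$ of a Lefschetz pencil exactly two points come together, at a distance of order $|\tau|^{1/2}$. So the second has multiplicity one.
\end{proof}

\noindent{\bf Stability.}
Write $\sigma^*\omega_{FS}=\omega_{FS}+\sqrt{-1}\partial\bar\partial\varphi_\sigma$ for $\sigma\in G$. Let $\nu(\sigma)$ and $J(\sigma)$ be the K-energy and Aubin's functional of $\varphi_\sigma$. The slope of a vector $v$ along a one parameter subgroup (1psg) $\lambda$ is defined by
\[
\log\|\lambda(\tau)v\|^2=\mu(\lambda,v)\log|\tau|^{-2}+O(1),\qquad \tau\to0 .
\]
Since \cite{LX14} it has been understood that one must disregard test configurations whose normalisation is trivial. We call the others, and the 1psg's that induce them, \emph{essential}. Accordingly, properness is measured against $J$. We say that $X\subset\PP^N$ is \emph{CM stable} if $\nu(\sigma)\to\infty$ whenever $J(\sigma)\to\infty$. This is the corresponding form of the condition ``closed orbit and finite stabiliser'' of \cite{PT04}.

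A polarised manifold $(X,L)$ is \emph{K-stable} if the Donaldson--Futaki invariant $\DF$ is positive for every essential ample test configuration of every exponent. This implies K-polystability, in which product configurations are allowed to have $\DF=0$. We regard $\Aut(X,L)$ as a subgroup of $\Aut(X)$.

\medskip
\noindent{\bf Filtrations.}
A filtration of a graded algebra $S$ is given by functions $\chi:S_m\to\mathbb Z\cup\{\infty\}$ such that the sets $\{\chi\ge a\}$ are subspaces, $\chi(\zeta\zeta')\ge\chi(\zeta)+\chi(\zeta')$, and $|\chi|=O(m)$ on $S_m\setminus 0$. For a subquotient $V$ of $S_m$, let $\wt(V)$ be the sum and $\av(V)$ the average of the jumping numbers of the induced filtration. Note that $\wt$ is additive in exact sequences.

We use the following facts from \cite{BHJ17}. An ample test configuration gives a filtration $\chi$ of $S=\bigoplus_{r|m}H^0(X,L^m)$, for some $r$, with $\gr_\chi S$ finitely generated and
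\begin{equation}\label{df}
\av(S_m)=F_0\,m-\tfrac12\DF+O(1/m).
\end{equation}
Enlarging $r$ and subtracting $F_0m$ from $\chi$, we may assume that $r$ is even and $F_0=0$. The configuration is then inessential exactly when the distribution of the jumping numbers of $S_m$, divided by $m$, tends to the Dirac mass at $0$.

\medskip
\noindent{\bf The quadric bundles.}
Let $C$ be an elliptic curve, $A$ a line bundle of degree $3$ on $C$, and $P\in\operatorname{Pic}^0(C)$. On $B=C\times C$ put
\[
D=A\boxtimes A^{-1},\qquad \Theta=(A\otimes P)\boxtimes(A\otimes P),
\]
\[
\cE_0=\cO w\oplus Dx\oplus\cO z\oplus D^{-1}y\oplus\cO u .
\]
Local sections $(\alpha,\beta,c)$ of the additive group $D^{-1}\oplus D\oplus\cO$ act on $\cE_0$ by
\begin{equation}\label{glue}
\begin{gathered}
w\mapsto w,\quad x\mapsto x+\alpha w,\quad y\mapsto y+\beta w,\quad z\mapsto z+cw,\\
u\mapsto u+\beta x+\alpha y+2cz+(\alpha\beta+c^2)w .
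\end{gathered}
\end{equation}
This action preserves $xy+z^2-uw$. Given $\alpha\in H^1(D^{-1})$ and $\beta\in H^1(D)$, twist $\cE_0$ by the cocycle $(\alpha,\beta,0)$ to get a bundle $\cE$. Define
\[
X_5(\alpha,\beta)=\{xy+z^2=uw\}\subset\operatorname{Proj}\operatorname{Sym}\cE,
\]
and let $X_4(\alpha,\beta)$ be its divisor $\{z=0\}$. These are smooth quadric bundles over $B$, of dimensions $5$ and $4$. They carry the line bundle $L_P=\cO(1)\otimes\Theta$.

By the K\"unneth formula and Serre duality, both $H^1(D^{-1})$ and $H^1(D)$ are isomorphic to $\operatorname{End}H^0(A)$. \emph{From now on $\alpha$ and $\beta$ correspond to the identity}, and $X_n=X_n(\alpha,\beta)$. Since $A$ has no base points, $\alpha$ is nonzero on every curve $C\times\{b\}$, and $\beta$ is nonzero on every $\{b\}\times C$.

\section{Statement of Results}
Our main result is the following.

\begin{theorem}\label{main}
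Let $n=4$ or $5$.
\begin{enumerate}
\item $L_P$ is ample on $X_n$ for every $P$.
\item If $P$ is not torsion, then $(X_n,L_P)$ is K-stable.
\item $\Aut^0(X_5,L_P)=\mathbb G_a$, and $\Aut(X_4,L_P)$ is finite.
\item If $P$ is torsion, then $(X_n,L_P)$ is not K-polystable.
\end{enumerate}
\end{theorem}

To relate this to the Double Chow point, let $\mu(X)$ be the average scalar curvature and set
\[
\kappa_X=2d+\frac{\mu(X)}{n+1}-(n+2),\qquad
W(\lambda)=\kappa_X\,\mu(\lambda,R_X)-2\mu(\lambda,f_\cD).
\]
This is the weight of \cite{PT04} with $\cD$ counted twice, as Proposition \ref{disc} requires. The next result extends the asymptotic formula of that paper to all degenerations, and replaces its singular term by an algebraic one.

\begin{theorem}\label{asymp}
Let $X\subset\PP^N$ be as in section 2. Uniformly on $G$,
\begin{multline*}
d\,\nu(\sigma)=\kappa_X\log\|\sigma R_X\|^2-2\log\|\sigma f_\cD\|^2\\
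+\log\frac{\|\Disc(\sigma R_X)\|^2}{\|\sigma R_X\|^{4d-4}}+O(1).
\end{multline*}
Along any 1psg the slope of $d\,\nu$ is $W(\lambda)-\varepsilon(\lambda)$, where
\[
\varepsilon(\lambda)=(2d-2)\mu(\lambda,R_X)-\mu(\lambda,\Disc R_X)\ge0 .
\]
The integer $\varepsilon(\lambda)$ is zero if and only if the limit cycle has no multiple components.
\end{theorem}

\begin{corollary}[Failure of the numerical criterion]\label{fail}
Let $P$ be nontorsion, and embed $X_5$ by any very ample power of $L_P$. For every essential 1psg, $W(\lambda)>0$ and the K-energy has positive slope. But the embedding is not CM stable.
\end{corollary}

A cscK manifold is K-polystable \cite{BDL20}, and $c_1(L_P)$ does not depend on $P$. So Theorem \ref{main} also gives the following at once.

\begin{corollary}
Let $P$ be nontorsion.
\begin{enumerate}
\item The fourfold $(X_4,L_P)$ is K-stable and has finite automorphism group, but $c_1(L_P)$ contains no cscK metric.
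\item The fivefold $(X_5,L_P)$ is K-polystable and its automorphism group is not reductive.
\end{enumerate}
Moreover, K-stability of a polarised manifold does not depend only on $c_1(L)$, and it is neither open nor constructible in smooth families.
\end{corollary}

\noindent\emph{Discussion.} Corollary \ref{fail} is unchanged if properness is taken modulo a maximal torus of automorphisms, as in \cite{DR24}, since that torus is trivial. In \cite{Tian14} properness is taken modulo all of $\Aut^0$. We do not decide whether K-stability implies that weaker property, nor whether it implies CM stability when the automorphism group is assumed finite.

\medskip
We now state the three main results that we quote. The first also fixes the positive constant factor in the K-energy.

\begin{theorem}[{\cite[Theorem A]{Paul12}}]\label{paul}
For $X\subset\PP^N$ as in section 2,
\[
d\,\nu(\sigma)=\log\|\sigma\Delta_X\|^2-\Big(n-\frac{\mu(X)}{n+1}\Big)\log\|\sigma R_X\|^2+O(1).
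\]
\end{theorem}

\begin{theorem}[{\cite[\S3]{WN14}}]\label{wn}
Let $\Gamma$ be a subsemigroup of a lattice, and let $m$ be a linear function that is positive on the closed cone of $\Gamma$ away from $0$. Let $c:\Gamma\to\mathbb R$ be superadditive with $|c|=O(m)$. Then there is a concave function $\hat c$ on the interior of the cone, homogeneous of degree one, such that $c(a_k)/m(a_k)\to\hat c(a)$ whenever $m(a_k)\to\infty$ and $a_k/m(a_k)$ tends to an interior point $a$.
\end{theorem}

\begin{theorem}[Boucksom, appendix to \cite{Sze15}]\label{bou}
Let $M$ be ample on a projective manifold $Z$. Let $V$ be a graded subalgebra of its section ring that contains an ample series and has volume less than that of $M$. Then there are $b\in Z$ and $\epsilon>0$ such that, for all $k$, every element of $V_k$ vanishes at $b$ to order at least $\lfloor\epsilon k\rfloor$.
\end{theorem}

For a filtration of the section ring, $V_k=\{\chi\ge ka\}$ contains an ample series whenever $a<\lim_k\max\chi/k$ \cite[Theorem 5.3]{BHJ17}.

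\section{Proof of Theorem \ref{main}}
\noindent{\bf Ampleness.}
We write $\langle a,b\rangle$ for the twist by a $\mathbb Q$-line bundle of bidegree $(a,b)$. The bundle $\cE_y=(\cE/(w,x,z))\otimes\Theta$ is the extension
\[
0\to\Theta D^{-1}\to\cE_y\to\Theta\to0
\]
with class $\alpha$. Its two pieces have bidegrees $(0,6)$ and $(3,3)$, so $\cE_y\langle0,-3\rangle$ is nef. On each $C\times\{b\}$ the extension does not split. All its quotients there have positive degree, so it is ample there \cite{Har71}. Thus $\cE_y\langle0,k\rangle$ is ample for large $k$, and by convexity $\cE_y$ is ample.

Next, $\cE'=(\cE/(w,z))\otimes\Theta$ is an extension of $\cE_y$ by a line bundle of bidegree $(6,0)$. So $\cE'\langle-\epsilon,0\rangle$ is nef for small $\epsilon>0$. By symmetry so is $\cE'\langle0,-\epsilon\rangle$, hence so is $\cE'\langle-\epsilon/2,-\epsilon/2\rangle$, and $\cE'$ is ample. Finally $\cE\otimes\Theta$ is an extension of $\cE'$ by $\Theta^{\oplus2}$, so it is ample. This proves (1).

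\medskip
\noindent{\bf The split ring.}
Until further notice $P$ is not torsion, and all degrees $m$ are multiples of an even integer $r$. Put
\[
L_{m,j}=\Theta^mD^j=(A^{m+j}P^m)\boxtimes(A^{m-j}P^m).
\]
Its bidegree is $(d_1,d_2)=(3m+3j,\,3m-3j)$. For $m>0$ and $|j|\le m$,
\begin{equation}\label{coh}
h^0(L_{m,j})=9(m^2-j^2),\qquad h^1(L_{m,j})=h^2(L_{m,j})=0 .
\end{equation}
For $j=\pm m$ this holds because $P^m$ is nontrivial.

Let $S^0$ be the section ring of $L_P$ on $X_n(0,0)$. It is graded by weights $\gamma=(j,t)$, where $x,y,z,w,u$ have weights $(1,0)$, $(-1,0)$, $(0,0)$, $(0,1)$, $(0,-1)$. A monomial of degree $m$ and weight $(j,t)$ has its coefficient in $H^0(L_{m,j})$. Put $e=n-3$. Eliminating $xy$, we see that the part with given $m$ and $j$ is
\begin{equation}\label{slice}
S^0_{m,j}=H^0\big(B\times\PP^e,\ L_{m,j}\boxtimes\cO(m-|j|)\big).
\end{equation}

\begin{proposition}\label{linear}
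Let $\chi$ be a filtration of $S^0$ compatible with the grading by weights. Suppose that $\wt(S^0_m)=o(m^{n+1})$ and $\wt(S^0_m)\ge-o(m^n)$. Then there is a rational linear form $\xi$ such that $\chi\le\xi(\gamma)$ on $S^0_{m,\gamma}\setminus0$. All but $o(m^n)$ of the jumping numbers in degree $m$ attain this bound.
\end{proposition}

We need two lemmas. The first is due to Kempf.

\begin{lemma}\label{kempf}
Let $Z$ be a product of elliptic curves and projective spaces. Let $M$ be an exterior product of very ample line bundles on the factors. For every filtration of the section ring and every $k\ge1$,
\[
\av H^0(M)\le\tfrac1k\av H^0(M^k).
\]
\end{lemma}
\begin{proof}
The map $\operatorname{Sym}^kH^0(M)\to H^0(M^k)$ is onto. The corresponding Hilbert point is fixed by a product of theta groups and special linear groups, and this product acts irreducibly on $H^0(M)$. The stabiliser of an unstable point lies in a proper parabolic subgroup \cite{Kem78}, so the point is semistable. Take a basis of $H^0(M)$ adapted to the filtration. Semistability provides a basis of $H^0(M^k)$, made of monomials, whose average weight is at least $k\av H^0(M)$.
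\end{proof}

\begin{lemma}\label{trap}
Let $F$ be convex on a compact interval, with modulus of continuity $\omega$, and let $p$ be a polynomial. The trapezoidal rule of mesh $\epsilon$ computes $\int pF$ with error $O(\epsilon\omega(\epsilon)+\epsilon^2\sup|F|)$.
\end{lemma}
\begin{proof}
The error on $[a,a+\epsilon]$ is
\[
O(\epsilon)\big(F(a)-2F(a+\epsilon/2)+F(a+\epsilon)\big)+O(\epsilon^2\omega(\epsilon)+\epsilon^3\sup|F|).
\]
The second differences of step $\epsilon/2$ are nonnegative. Their sum telescopes to at most $2\omega(\epsilon)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
\emph{Step 1. The limit functions.}
If $n=5$, let $\bar S$ be the graded ring of $S^0$ for the powers of the ideal sheaf $(x,y)$, with the induced filtration $\chi$. The equation of the quadric becomes $z^2=uw$. Let $\ell$ denote the degree in $u,z,w$. Then $\bar S$ has one summand $\bar S_v=H^0(L_{m,j})$ for each integral point $v=(m,j,\ell,t)$ of the cone
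\[
\cC=\{|t|\le\ell\le m-|j|\}
\]
with $r|m$ and $j+\ell$ even. If $n=4$, let $\bar S=S^0$, $v=(m,j,t)$ and $\cC=\{|j|+|t|\le m\}$, with $j+t$ even. In both cases the product in $\bar S$ is the product of sections on $B$.

Fix $b=(b_1,b_2)\in B$. A section has an order $\tau_1$ along $\{b_1\}\times C$, and its leading coefficient has an order $\tau_2$ at $b_2$. The pairs $\tau$ that occur in $\bar S_v$ satisfy $0\le\tau_i\le d_i$, and they include all those with $0\le\tau_i\le d_i-2$. Let $c(v,\tau)$ be the largest value of $\chi$ on sections with orders $\tau$. This function is superadditive, and its values for fixed $v$ are the jumping numbers of $\bar S_v$.

Let $G_b$ be the limit function of Theorem \ref{wn}. It extends continuously to the closed polyhedral cone $\{v\in\cC,\ 0\le\tau_i\le d_i\}$ \cite[Theorem 10.3]{Roc70}. We have $c\le G_b$ everywhere. Indeed, if $a_0$ is an interior point of the semigroup, then $G_b(ka+a_0)\ge kc(a)+c(a_0)$, and we let $k\to\infty$. For $\theta\in[0,1]^2$ put
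\[
\phi_\theta(v)=G_b(v,\theta_1d_1,\theta_2d_2),\qquad
\phi=\int_{[0,1]^2}\phi_\theta\,d\theta .
\]
These functions are concave and continuous on $\cC$. At interior lattice points $\phi(v)=\lim\av(\bar S_{kv})/k$, so $\phi$ does not depend on $b$. Lemma \ref{kempf} and $c\le G_b$ give
\begin{equation}\label{avphi}
\av(\bar S_v)\le\phi(v)\qquad(|j|<m).
\end{equation}

\emph{Step 2. The function $\phi$ is linear in $(j,t)$.}
Let $f$ be the convex function $-\phi$ on the section $m=1$ of $\cC$. There we write $s$ for $j$, and we set $h=1-|s|$ and $p=1-s^2=h(2-h)$. For $0\le\ell\le h$ define a convex function $F$ by
\[
F(s,\ell)=\begin{cases}
\tfrac12\big(f(s,\ell)+f(s,-\ell)\big)&(n=4),\\[2pt]
\tfrac12\int_{-1}^1f(s,\ell,a\ell)\,da&(n=5).
\end{cases}
\]
The mean of $f$ over the slice with given $s$ is
\[
\bar F(s)=\frac e{h^e}\int_0^h\ell^{e-1}F(s,\ell)\,d\ell=e\int_0^1a^{e-1}F(s,ah)\,da .
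\]
It is continuous, and it is convex on $[-1,0]$ and on $[0,1]$. Put $\kappa(s)=F(s,h)-\bar F(s)$, and define
\[
\delta_m(j)=-\av(S^0_{m,j})-m\bar F(j/m),\qquad
\delta(s)=\liminf_m\delta_m(\lfloor sm\rfloor).
\]
We bound $\delta$ from below in two ways. First apply Lemma \ref{kempf} to \eqref{slice}, estimate $\av(S^0_{km,kj})$ by \eqref{avphi}, and let $k\to\infty$. This gives $\delta_m(j)\ge0$. Second, we claim that
\begin{equation}\label{second}
\delta\ge c_e\,\frac eh\,\kappa+\rho,\qquad c_1=1,\quad c_2=\tfrac34 .
\end{equation}
Here $\rho(s)\ge0$ depends linearly on $f$, and $\kappa(s)=\rho(s)=0$ only if $F(s,\cdot)$ is constant and $f$ is affine in $t$ on the slice.

Put $k=m-|j|$. If $n=4$, the slice has $k+1$ equally spaced points. By convexity the mean of $f$ over them is at least $(k\bar F+F(s,h))/(k+1)$. So \eqref{avphi} gives the claim with $\rho=0$.

If $n=5$, let $H(s,\ell)=\frac12(f(s,\ell,\ell)+f(s,\ell,-\ell))-F(s,\ell)\ge0$. For an integer $\ell$, the sum of $f(s,\ell/m,t/m)$ over $|t|\le\ell$ is at least $(2\ell+1)F+H$, evaluated at $(s,\ell/m)$. Sum this over $\ell=k,k-2,\dots$. By Lemma \ref{trap} the result is
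\[
m^2\int_0^h\ell F\,d\ell+m\Big(hF(s,h)+\frac12\int_0^h(F+H)\,d\ell\Big)+o(m),
\]
uniformly in $s$. The number of points is $\binom{k+2}2=\frac12m^2h^2+\frac32mh+1$. Hence \eqref{second} holds with
\[
\frac{h^2}2\rho=\Big[\frac h4F(s,h)+\int_0^h\Big(\frac12-\frac{3\ell}{2h}\Big)F\,d\ell\Big]+\frac12\int_0^hH\,d\ell .
\]
The bracket vanishes on affine functions of $\ell$. On $(a-\ell)_+$, with $0<a<h$, it equals $\frac14a^2(1-a/h)>0$. So it is positive on every convex function that is not affine. Also, $H=0$ only if $f$ is affine in $t$. The claim follows.

Now sum over $j$. We have
\[
-\wt(S^0_m)=\sum_{|j|<m}\dim S^0_{m,j}\,\big(m\bar F(j/m)+\delta_m(j)\big),
\]
\[
\dim S^0_{m,j}=\frac9{e!}\,m^{n-1}p\,\Big(h^e+\binom{e+1}2\frac{h^{e-1}}m+O(m^{-2})\Big).
\]
By Theorem \ref{wn}, the first hypothesis on $\wt(S^0_m)$ says that $\int_{-1}^1 ph^e\bar F\,ds=0$. By Lemma \ref{trap} and Fatou's lemma, the second then gives
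\begin{equation}\label{ineq}
\int_{-1}^1p\,\Big(\binom{e+1}2h^{e-1}\bar F+h^e\delta\Big)ds\le0 .
\end{equation}

All these relations persist when $f$ and $\delta$ are replaced by their even parts in $s$. We make this replacement, and write $g(h)=\bar F(1-h)$, a convex function on $[0,1]$. Now $F$ is nondecreasing in $s\ge0$. So for $h'<h=1-s$,
\[
g(h')\ge\frac e{h'^e}\int_0^{h'}\ell^{e-1}F(s,\ell)\,d\ell ,
\]
with equality at $h'=h$. Differentiating, and using both bounds on $\delta$, we get almost everywhere
\begin{equation}\label{gprime}
g'\le\frac eh\,\kappa,\qquad \delta\ge c_e\,g'_+ ,
\end{equation}
where $g'_\pm=\max(\pm g',0)$. Introduce $Q$ and $K=c_eph^e-Q$ by
\[
\begin{array}{lll}
e=1:& Q=\frac15h^2(1-h)(5-2h),& K=\frac15h^2(5+2h-2h^2),\\[4pt]
e=2:& Q=\frac16h^3(1-h)(12-5h),& K=\frac1{12}h^3(-6+25h-10h^2).
\end{array}
\]
Then $Q'=p(1-\frac85h)$ for $e=1$, and $Q'=p(3h-\frac{25}6h^2)$ for $e=2$. Since $\int_0^1 ph^eg\,dh=0$, an integration by parts in \eqref{ineq} gives
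\[
0\ge\int_0^1\big(c_eph^eg'_+-Qg'\big)dh=\int_0^1Kg'_+\,dh+\int_0^1Qg'_-\,dh .
\]
We have $Q>0$ on $(0,1)$. Also $\int_a^1K>0$ for $0\le a<1$. This is clear for $e=1$. For $e=2$, $K$ changes sign once, from negative to positive, and $\int_0^1K=11/72$. Since $g'_+$ is nondecreasing, both integrals on the right are nonnegative, and they vanish only if $g'=0$.

Hence $g=0$, and $\delta=0$ almost everywhere by \eqref{ineq}. Then \eqref{gprime} gives $\kappa\ge0$, and \eqref{second} gives $\kappa=\rho=0$. So $F=0$ and $f$ is affine in $t$. For the original $f$, this says that the sum of its four reflections in $s$ and $t$ is zero. These are convex, so $f$ is affine, and in fact linear in $(s,t)$. Thus $\phi(v)=\xi(j,t)$ for a linear form $\xi$.

By symmetry, $\sum_v\xi(v)\dim\bar S_v=0$ in each degree. Therefore
\begin{equation}\label{defect}
\sum_{\deg v=m}\dim\bar S_v\,\big(\xi(v)-\av(\bar S_v)\big)=-\wt(S^0_m)=o(m^n),
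\end{equation}
because every term is nonnegative by \eqref{avphi}.

\medskip
\emph{Step 3. $G_b=\xi$.}
The $\phi_\theta$ are concave, they depend continuously on $\theta$, and their mean is linear. So each of them is linear. Let $v_1,v_2\in\cC$ be the points with $(d_1,d_2)=(1,0)$ and $(0,1)$. Then $\psi_i(\theta_i)=\phi_\theta(v_i)$ is a concave function of $\theta_i$ alone.

Let $0<\theta_1<1$ and $\theta'=(\theta_1',\theta_2)$. For large $a$, the superadditivity of $G_b$ gives
\[
\phi_{\theta'}(v)+a\,\psi_1\big(\theta_1+(\theta_1-\theta_1')d_1/a\big)\le\phi_\theta(v+av_1)=\phi_\theta(v)+a\,\psi_1(\theta_1).
\]
Let $a\to\infty$. We find that $d_1\psi_1'(\theta_1)$, wherever it exists, is a supergradient of the concave function $\theta_1\mapsto\phi_\theta(v)$. The same holds for the second variable. After subtracting constants so that $\int_0^1\psi_i=0$, we obtain
\begin{equation}\label{split}
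\phi_\theta(v)=\xi(v)+d_1\psi_1(\theta_1)+d_2\psi_2(\theta_2).
\end{equation}

Take integers $0\le k_i\le d_i-3$ and put $\theta_i=k_i/d_i$. Break $\bar S_v$ into the following subquotients:
\begin{itemize}
\item the subspace $\tau_1\ge k_1$;
\item for each $i<k_1$, the piece $\tau_1=i$, $\tau_2\ge k_2$;
\item the lines $\tau=(i,i')$ with $i<k_1$ and $i'<k_2$.
\end{itemize}
Those of the first two kinds are complete very ample linear systems on $B$ or on $C$. By Lemma \ref{kempf}, the average on each is at most the mean of $G_b$ over the corresponding rectangle or segment. On the lines we use $c\le G_b$. For a concave function $\psi$ one has
\[
\sum_{0\le i<k}\psi(i/d)\le d\int_0^{k/d}\psi+\tfrac12\big(\psi(0)-\psi(k/d)\big).
\]
Adding up with the help of \eqref{split}, we find
\[
\psi_1(\theta_1)-\psi_1(0)+\theta_1\big(\psi_2(\theta_2)-\psi_2(0)\big)\le2\big(\xi(v)-\av(\bar S_v)\big).
\]
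By \eqref{defect}, the right side tends to zero along some sequence of $v$ with $d_1,d_2\to\infty$. Hence, for every $b$ and every $\theta$,
\begin{equation}\label{psi}
\psi_1(\theta_1)-\psi_1(0)+\theta_1\big(\psi_2(\theta_2)-\psi_2(0)\big)\le0 .
\end{equation}

Fix an interior lattice point $v$. The range $[a_-,a_+]$ of $G_b(v,\cdot)$ is the support of the limit distribution of the jumping numbers of $\bar S_{kv}$, divided by $k$. So it does not depend on $b$. Suppose that $a_-<a_-+\epsilon<a_+$. Theorem \ref{bou} applies to the series $\{\chi\ge k(a_-+\epsilon)\}\subset\bar S_{kv}$. Since $\tau_1+\tau_2$ is at least the multiplicity at $b$, it gives a point $b$ with $G_b(v,0)\le a_-+\epsilon$.

For this $b$, \eqref{split} shows that $\psi_i(0)\le\min\psi_i+\epsilon$. Taking $\theta_2=0$ in \eqref{psi} gives $\psi_1\le\psi_1(0)$. Taking $\theta_1=1$ gives $\psi_2\le\psi_2(0)+\epsilon$. Thus $a_+-a_-\le(d_1+2d_2)\epsilon$, which is false for small $\epsilon$. So $G_b=\xi$, and consequently $\chi\le\xi$.

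\medskip
\emph{Step 4. Integrality.}
The gaps between $\xi(\gamma)$ and the jumping numbers are nonnegative, and by \eqref{defect} their sum is $o(m^n)$. The weights form a lattice, and each weight with $|j|+|t|\le m/2$ has multiplicity at least a fixed positive multiple of $m^{n-2}$. Suppose that $\xi(\gamma_0)\notin\mathbb Z$ for some $\gamma_0$ in this lattice. Then one of $\xi(\gamma)$ and $\xi(\gamma+\gamma_0)$ always stays a fixed distance from $\mathbb Z$. The sum of the gaps would be at least a positive multiple of $m^n$. So $\xi$ is integral on the lattice, the gaps are integers, and all but $o(m^n)$ of them vanish.
\end{proof}

\noindent{\bf Subalgebras of density one.}
Say that a graded subalgebra $\cA\subset S^0$ has \emph{density one} if $\dim S^0_m/\cA_m=o(m^n)$.

\begin{lemma}\label{extend}
Let $\cA$ have density one, and let $S'$ be the section ring of a line bundle $M$ on a projective manifold. Every injective graded homomorphism $\Phi:\cA\to S'$ extends to an injective graded homomorphism $S^0\to S'$.
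\end{lemma}
\begin{proof}
Let $0\ne\zeta\in S^0_k$, and fix an integer $i\ge1$. The elements $a\in\cA_m$ with $\zeta a\in\cA$ and $\zeta^{im}a\in\cA$ form a subspace of codimension $o(m^n)$. So for large $m$ there is a nonzero one. Thus $\cA$ and $S^0$ have the same field of fractions, and $\Phi(\zeta)=\Phi(\zeta a)/\Phi(a)$ is a well defined rational section of $M^k$. Suppose that it has a pole along a prime divisor $Y$. Since $\Phi(\zeta)^{im}\Phi(a)$ is regular, $\Phi(a)$ vanishes along $Y$ to order at least $im$. Then $M-iY$ is $\mathbb Q$-effective for every $i$, which is absurd.
\end{proof}

\noindent{\bf K-stability.}
Let $S$ be the section ring of $(X_n,L_P)$. Let $\chi$ come from a test configuration with $\DF\le0$, normalised so that $F_0=0$. We must show that the configuration is inessential.

For $q\in[-1,1]$ put $\eta_q=t+qj$. Let $q^\pm$ be the order on weights that compares $\eta_q$ first and $\pm j$ second. We use $q^+$ for $q<1$ and $q^-$ for $q>-1$. The gluing \eqref{glue} changes a monomial by terms whose weights are larger by sums of $(1,1)$ and $(-1,1)$. These two vectors are positive in all our orders. Hence, for such an order $\prec$, a nonzero $\zeta\in S_m$ has a well defined lowest weight $\gamma_\prec(\zeta)$ and an initial term $\ini_\prec\zeta\in S^0$. By \eqref{coh}, $\gr_\prec S=S^0$.

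In the same way, for rational $q$, the terms $\ini_q\zeta$ of lowest $\eta_q$ make up a ring $S^{(q)}$. It is $S^0$ for $|q|<1$. It is the section ring of $X_n(\alpha,0)$ for $q=1$, and that of $X_n(0,\beta)$ for $q=-1$.

The filtration induced by $\chi$ on $\gr_\prec S$ has the same jumping numbers as $\chi$. By \eqref{df}, Proposition \ref{linear} applies to it. We get a linear form $\xi_\prec$ with
\begin{equation}\label{bound}
\chi(\zeta)\le\xi_\prec(\gamma_\prec(\zeta))\qquad\text{for all }\zeta\ne0 .
\end{equation}
Call $\zeta$ \emph{extremal} if equality holds. Products of extremal elements are extremal, and their initial terms span a subalgebra $\cA_\prec$ of density one. In particular,
\begin{itemize}
\item[$(*)$] the points $\gamma_\prec(\zeta)/\deg\zeta$, with $\zeta$ extremal, are dense in the square $|j|+|t|\le1$.
\end{itemize}
Thus an inequality between two linear forms at all these points forces the forms to be equal.

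\begin{lemma}\label{opp}
Let $q$ be rational and let $\prec$ be $q^\pm$. Write $\xi_\prec=a\eta_q+a'(\pm j)$, and suppose that $a'<0$. Then $|q|<1$, and $\ini_q\zeta=\ini_\prec\zeta$ for every extremal $\zeta$.
\end{lemma}
\begin{proof}
Let $\zeta\ne\zeta'$ be extremal with the same initial term, of weight $\gamma$. Then $\chi(\zeta-\zeta')\ge\xi_\prec(\gamma)$, and $\gamma'=\gamma_\prec(\zeta-\zeta')\succ\gamma$. If $\eta_q(\gamma')=\eta_q(\gamma)$, then $\xi_\prec(\gamma')<\xi_\prec(\gamma)$, contrary to \eqref{bound}. So $\ini_q\zeta=\ini_q\zeta'$.

Therefore $\ini_\prec\zeta\mapsto\ini_q\zeta$ defines an injective homomorphism $\Phi:\cA_\prec\to S^{(q)}$. It preserves the $\eta_q$-grading and initial terms. By Lemma \ref{extend} it extends to $S^0$. The extension has the same two properties, since every weight vector of $S^0$ is a quotient of weight vectors of $\cA_\prec$. It is an isomorphism because the dimensions agree.

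Suppose that $q=1$. The part of $S^{(1)}$ with $\eta_1=-m$ in degree $m$ is $\bigoplus_mH^0(\operatorname{Sym}^m\cE_y)$. It is finitely generated, since $\cE_y$ is ample. The corresponding part of $S^0$ is not finitely generated, because $j/m$ comes arbitrarily close to $-1$ on it but, by \eqref{coh}, never equals $-1$. This is a contradiction. The case $q=-1$ is symmetric.

So $|q|<1$, and $\Phi$ is an automorphism of $S^0$. It induces an automorphism of the function field of $X_n(0,0)$. Every rational map from a quadric to $B$ is constant, so $\Phi$ carries $\mathbb C(B)$ into itself. As it preserves initial terms, it is the identity on $\mathbb C(B)$. In a basis of monomials, the entries of $\Phi$ are therefore rational maps of line bundles $L_{m,j}\dashrightarrow L_{m,j'}$, with $|j|<m$, that take global sections to global sections. They are regular because $L_{m,j}$ is globally generated. Since $H^0(D^i)=0$ for $i\ne0$, they vanish unless $j'=j$. Thus $\Phi$ preserves all weights, and so it is the identity.
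\end{proof}

We claim that $\xi_\prec$ does not depend on the order. Given $q<1$, use $(*)$ to choose finitely many elements $\zeta_i$, extremal for $q^+$, whose weights $\gamma_i$ have $0$ in the interior of their convex hull. Let $\prec$ belong to a parameter slightly larger than $q$. Then $\gamma_\prec(\zeta_i)=\gamma_i$, so $\xi_\prec(\gamma_i)\ge\chi(\zeta_i)=\xi_{q^+}(\gamma_i)$. Hence $\xi_\prec=\xi_{q^+}$. Likewise $\xi_\prec=\xi_{q^-}$ for parameters slightly smaller than $q$.

Since $[-1,1]$ is connected, it remains to show that $\xi_{q^+}=\xi_{q^-}$ for $|q|<1$. For irrational $q$ the two orders coincide. For rational $q$, write $\xi_{q^+}=a\eta_q+a'j$. If $a'\ge0$, then every $\zeta$ that is extremal for $q^-$ satisfies
\[
\xi_{q^-}(\gamma_{q^-}(\zeta))=\chi(\zeta)\le\xi_{q^+}(\gamma_{q^+}(\zeta))\le\xi_{q^+}(\gamma_{q^-}(\zeta)).
\]
If $a'<0$, then by Lemma \ref{opp} every $\zeta$ that is extremal for $q^+$ has the same lowest weight $\gamma$ in both orders. So $\xi_{q^+}(\gamma)=\chi(\zeta)\le\xi_{q^-}(\gamma)$. In either case $(*)$ proves the claim.

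Call the common form $\xi$. Lemma \ref{opp}, applied to the orders $1^-$ and $(-1)^+$, gives $\xi(-1,1)\ge0$ and $\xi(1,1)\ge0$. So $\xi=a\eta_q$ with $a\ge0$ and $q\in[-1,1]$ rational. By symmetry we may assume that $q\ge0$.

Suppose that $a>0$, and use the order $q^-$. By \eqref{bound} there is a natural homomorphism $\gr_\chi S\to S^{(q)}$. Its image is finitely generated and contains $\ini_q\zeta$ for every extremal $\zeta$. The gluing for $S^{(q)}$ does not involve $\beta$. So the coefficient of $x^m$ in an element of degree $m>0$ is a global section of $L_{m,m}$, and it vanishes by \eqref{coh}. Thus each generator involves only weights with $j<m$. It follows that there is an $\epsilon>0$ with $j\le(1-\epsilon)m$ throughout the image. This contradicts $(*)$.

Hence $\xi=0$, and all but $o(m^n)$ of the jumping numbers of $S_m$ vanish. The test configuration is inessential. This proves (2).

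\medskip
\noindent{\bf Automorphisms.}
A nontrivial action of $\mathbb C^*$ on $X_n$ would give two essential product configurations with opposite invariants, contrary to (2). So, for every $P$, the linear group $\Aut^0(X_n,L_P)$ is unipotent. It acts trivially on the abelian surface $B$. Its Lie algebra therefore consists of nilpotent sections of the orthogonal Lie algebra bundle of the quadric bundle.

The initial terms of these sections are nilpotent weight vectors. They span a subalgebra of the same dimension in the corresponding algebra for $X_n(0,0)$. The latter is $\mathfrak{so}_2\oplus\mathfrak{so}_{n-2}$, because $H^0(D^{\pm1})=0$. For $n=4$ it has no nonzero nilpotent element. For $n=5$ the subalgebra cannot contain both root vectors, so its dimension is at most one. Finally, the constants $c$ in \eqref{glue} commute with the gluing, and they give an effective action of $\mathbb G_a$ on $(X_5,L_P)$. This proves (3).

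\medskip
\noindent{\bf The torsion case.}
Let $P$ be torsion. The family $X_n(\tau\alpha,\tau\beta)$, $\tau\in\mathbb C$, carries the action of $\mathbb C^*$ given by the weight $t$. A section on $X_n$, rescaled by a power of $\tau$, extends over the family. Its value on $X_n(0,0)$ is its term of lowest $t$.

Let $m$ be large and divisible. Then $L_{m,0}$ and $L_{m,\pm m}$ are globally generated. All multiples of $x^m$, $y^m$ and $w^m$ by global sections of these bundles occur as lowest terms. Indeed, monomials with $t>0$ have $|j|<m$, so they contribute no $H^1$. All multiples of $u^m$ occur as well, by Serre vanishing for the ideal of the section $\{w=x=y=z=0\}$ of $X_n$. These sections have no common zero on $X_n(0,0)$. So $L_P$ is relatively semiample on the family.

The ample model is a normal test configuration, whose filtration is given by the lowest value of $t$. The bundles $L_{m,\pm m}$ have cohomology of dimension $O(m)$, and the other $L_{m,j}$ still satisfy \eqref{coh}. So each step of the filtration has the same dimension as in the nontorsion case, up to $O(m)$. The symmetry $t\mapsto-t$ now gives $\wt(S_m)=O(m^2)$. Thus $\DF=0$, and the configuration is essential. It is not a product, because $X_n$ has no action of $\mathbb C^*$. This proves (4) and completes the proof of Theorem \ref{main}. \hfill$\Box$

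\section{K-Energy Asymptotics and the Numerical Criterion}
\begin{proof}[Proof of Theorem \ref{asymp}]
A product of nonzero forms on the flag variety is nonzero. By compactness of the unit spheres, the norm of a product is comparable to the product of the norms. Proposition \ref{disc} therefore gives
\[
\log\|\sigma\Delta_X\|^2=\log\|\Disc(\sigma R_X)\|^2-2\log\|\sigma f_\cD\|^2+O(1).
\]
Substitute this in Theorem \ref{paul}. Since $\kappa_X=(2d-2)-\big(n-\frac{\mu(X)}{n+1}\big)$, we obtain the formula for $\nu$, and with it the slope.

The function $\|\Disc(R)\|/\|R\|^{2d-2}$ is continuous on the projective space of forms $R$. So $\varepsilon(\lambda)\ge0$, with equality exactly when the limit Chow form has nonzero discriminant. A general pencil meets a reduced divisor transversally. Hence equality holds exactly when the limit form is square free, that is, when the limit cycle has no multiple components.
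\end{proof}

\begin{proof}[Proof of Corollary \ref{fail}]
The slope of $\nu$ along $\lambda$ is a positive multiple of the invariant $\DF$ of a normalised base change of the associated test configuration \cite{BHJ17,BHJ19}. If $\lambda$ is essential, then so is this base change. The slope is then positive by Theorem \ref{main}. By Theorem \ref{asymp}, $W(\lambda)>\varepsilon(\lambda)\ge0$.

On the other hand, the action of $\mathbb G_a$ gives unipotent elements $\sigma_c\in G$ with $\|\sigma_c\|\to\infty$ as $c\to\infty$. Since $\mathbb G_a$ has no nontrivial characters, they fix the vectors $R_X$ and $\Delta_X$. So $\nu(\sigma_c)$ is bounded, by Theorem \ref{paul}. By an observation of Paul (see \cite[Lemma 3.2]{Tian14}), $J(\sigma)$ is a positive multiple of
\[
\log\|\sigma\|^2-\frac1{(n+1)d}\log\|\sigma R_X\|^2+O(1).
\]
Hence $J(\sigma_c)\to\infty$, and the embedding is not CM stable.
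\end{proof}

\end{document}
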